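# Two-dimensional invasion percolation with trapping

Claude

*Autonomous unpublished manuscript*

**Abstract.** In invasion percolation, a cluster grows by repeatedly absorbing the neighboring site of least weight. In the version with trapping, it may not enter regions that it has already surrounded. Simulations from the early 1980s onward suggest that this rule lowers the fractal dimension in the plane, but the effect seems to depend on the lattice and has been disputed.

We prove that on the square and triangular lattices, trapping reduces the invaded volume by a power of the radius. On the triangular lattice we show that the cluster has an almost sure mass dimension $D$, and that $7/4<D<91/48$. On the square lattice with both diagonals added, by contrast, trapping costs at most a power of a logarithm. The proofs involve a shielding mechanism similar to one that van den Berg and Nolin used for forest fires with boundary ignitions.

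## 1 Introduction

### 1.1 Background and motivation

Let $G$ be the square lattice $\mathbb Z^2$ or the triangular lattice $\mathbb T$, which we draw as $\mathbb Z^2$ with one diagonal added to each face. Give the sites independent weights $U_v$, uniform on $[0,1]$. In *invasion percolation*, only the origin is invaded at first. At each step, the process invades the site of least weight among the uninvaded neighbors of the invaded set. We write $\mathcal I$ for the set of sites eventually invaded.

In *invasion percolation with trapping*, the choice is restricted to neighbors lying in the infinite component of the uninvaded set. We write $\mathcal T$ for the resulting cluster. These processes describe the slow displacement of one fluid by another in a porous medium [CKLW82, WW83]. Trapping applies when the displaced fluid is incompressible, so that a pocket with no route to the outside cannot be emptied.

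The size of $\mathcal I$ is well understood. Let $B_n=[-n,n]^2\cap\mathbb Z^2$, and let $\pi_1(n)$ be the one-arm probability of critical percolation. Zhang [Zh95] and Járai [Ja03] showed that the invaded volume in $B_n$ behaves like $n^2\pi_1(n)$. On $\mathbb T$ this corresponds to the dimension $91/48\approx1.896$ [LSW02].

Whether trapping changes this dimension is a question as old as the model. Wilkinson and Willemsen [WW83] measured about $1.82$ on the square lattice, and later simulations placed the model in its own universality class [SKPS99]. Other authors expected the dimension to be unchanged; see [PMB96, Appendix A]. Knackstedt, Sahimi and Sheppard [KSS02] found that the measured value depends on the lattice, and crosses over to $1.896$ when the coordination number is large. The threshold at which trapping sets in was studied in [PNM90]. We know of no rigorous result separating the growth rates of $\mathcal T$ and $\mathcal I$, or showing that $\mathcal T$ has a dimension.

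### 1.2 Main results

Our first result says that trapping does change the growth exponent.

**Theorem 1.1.** *Let $G$ be $\mathbb Z^2$ or $\mathbb T$. There exist $c,C>0$ such that $\mathbb E|\mathcal T\cap B_n|\le Cn^{2-c}\pi_1(n)$ for all $n\ge1$. Moreover, almost surely,*
$$|\mathcal T\cap B_n|\le n^{-c}\,|\mathcal I\cap B_n|\quad\text{for all large } n.$$

On the triangular lattice the new exponent exists. It lies strictly between the dimension of percolation interfaces and that of percolation clusters.

**Theorem 1.2.** *Let $G=\mathbb T$. There is a constant $D$ with $\frac74<D<\frac{91}{48}$ such that, almost surely,*
$$\lim_{n\to\infty}\frac{\log|\mathcal T\cap B_n|}{\log n}=\lim_{n\to\infty}\frac{\log\mathbb E|\mathcal T\cap B_n|}{\log n}=D.$$

The same definitions make sense on a lattice where paths can cross each other, and there the outcome is different.

**Proposition 1.3.** *On $\mathbb Z^2$ with both diagonals added to each face, almost surely $|\mathcal I\cap B_n|\le C(\log n)^2|\mathcal T\cap B_{2n}|$ for all large $n$.*

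So the effect of trapping does depend on the lattice, as reported in [KSS02], but the crossover has not yet occurred on $\mathbb T$. We do not compute $D$. We also do not prove that a dimension exists on $\mathbb Z^2$.

### 1.3 Discussion

#### 1.3.1 Connections with forest fires

Van den Berg and Nolin [BN24] study forests ignited from their boundary, and two ideas from their work have counterparts here.

The first is a pair of nested circuits. An outer occupied circuit burns while an inner vacant circuit still shields the center, which is then cut off for good. The same pair traps a site here, because the invader exhausts the outer circuit before it can afford to cross the inner one. This gives Theorem 1.1.

The second is their *cone sites*: sites with a long arm in a cone that no earlier fire has entered. They control the earlier damage by a first moment over near-critical time windows, and count localized cone sites by a second moment. Our *protected sites* play this role in the lower bound of Theorem 1.2. Reserving a fixed cone would cost a power of the scale, and would miss the exponent. We therefore let the free route depend on the percolation parameter. Most of our work goes into gluing these routes, for all parameters at once.

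#### 1.3.2 Other ingredients

The gluing follows the general plan of Kesten's separation of arms [Ke87], with interface explorations as in [GPS13]. Existing separation results concern finitely many arms and do not cover our event. Comparing the invasion with circuits at several parameters is a standard method for $\mathcal I$ [CCN85, Ja03, DSV09]. Lemma 3.1 is known in the simulation literature [Ma16]. The existence of $D$ uses the near-critical scaling limit of Garban, Pete and Schramm [GPS18a].

### 1.4 Organization of the paper

Section 2 collects the percolation estimates. Section 3 introduces traps, and proves Theorem 1.1 and Proposition 1.3. Section 4 defines the event that replaces a free cone, and proves that its probability is quasi-multiplicative. Section 5 proves Theorem 1.2.

## 2 Near-critical percolation in 2D

### 2.1 Setting and notations

Let $\|\cdot\|$ be the sup norm. Put $B_n(v)=v+B_n$ and $A_{r,R}(v)=B_R(v)\setminus B_r(v)$, omitting $v$ when it is $0$. The inner and outer boundaries of $A_{r,R}$ consist of its sites adjacent to $B_r$ and to $B_R^c$, respectively. A *crossing*, or *arm*, is a path in the annulus joining them. A *circuit* of the annulus is always required to surround $B_r$.

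We may assume that all weights are distinct. A site is *$p$-open* if $U_v\le p$ and *$p$-closed* otherwise, and we call $p$ a *level*. On $\mathbb Z^2$, closed paths may use diagonals. An annulus has an open crossing if and only if it has no closed circuit. We write $p_c$ for the critical level. Constants $c,C>0$ may change from line to line.

On $\mathbb T$, the innermost circuit with weights $\ge p$ can be found by revealing only the weights on and inside it. Each of its sites is joined to the inner boundary by a path whose other sites have weights $<p$. The symmetric statements hold for the outermost circuit with weights $\le p$.

### 2.2 Classical properties

Let $L(p)$ be the characteristic length, with $L(p_c)=\infty$. At $p_c$, let $\pi_1(r,R)$ be the probability of an open crossing of $A_{r,R}$. For $k\ge2$, let $\pi_k(r,R)$ be that of $k$ disjoint arms with both colors present, alternating when $k=4$. We set $\pi_k(r,R)=1$ if $R<2r$, and $\pi_k(R)=\pi_k(1,R)$. Define
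$$\varepsilon(n)=\frac1{n^2\pi_4(n)},\qquad W_M(n)=[\,p_c-M\varepsilon(n),\ p_c+M\varepsilon(n)\,].$$
We normalize $\pi_4(n)$ as in [GPS18a]; other conventions differ by bounded factors. Properties (i) and (ii) hold on both lattices [Ke87, No08]. The others concern $\mathbb T$.

(i) *Crossing estimates.* For $n\le KL(p)$, a $4n\times n$ rectangle has a lengthwise open crossing with probability at least $c(K)$, and likewise for a closed one. These are the Russo–Seymour–Welsh (RSW) bounds. For $p<p_c$, it has a widthwise open crossing with probability at most $Ce^{-cn/L(p)}$. The same bound holds for closed crossings when $p>p_c$.

(ii) *Scaling relations.* For fixed $M>0$, the ratio $L(p_c\pm M\varepsilon(n))/n$ stays bounded away from $0$ and $\infty$ for large $n$. Its upper limit tends to $0$ as $M\to\infty$. Below $L(p)$, arm probabilities at $p$ are comparable to those at $p_c$. They are quasi-multiplicative, and $\pi_1(r,R)\ge cr/R$.

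(iii) *Exponents* [LSW02, SW01]. For each $\kappa>0$, $\pi_k(r,R)$ lies between $c(r/R)^{\alpha_k+\kappa}$ and $C(r/R)^{\alpha_k-\kappa}$. Here $\alpha_1=5/48$ and $\alpha_k=(k^2-1)/12$ for $k\ge2$, whatever the order of the colors. Three arms in a half-plane have exponent $2$. In particular, for $1\le u\le S$,
$$\varepsilon(S)/\varepsilon(u)\le C(u/S)^{0.7},\qquad \pi_2(u,S)\ge c(u/S)^{1/2}.\tag{2.1}$$

(iv) *Stability in a window* ([GPS18b, Section 1.3], [Ki15, Section 2.2]). By a *$W_M(S)$-arm* we mean an arm that is open at the top level of $W_M(S)$, or closed at its bottom level. For radii at most $MS$, an arm event formed with such arms has probability at most $C(M)$ times its critical probability. This also holds in a half-plane, for radii proportional to $S$ and $S$ large.

(v) *Scaling limit* ([GPS18a], with the treatment of annulus events in [GPS13, Section 2]). Fix finitely many reals $\lambda_i$ and polygonal annuli $Q_i$. Consider the events that $sQ_i$ contains an open circuit, or a closed circuit, at level $p_c+\lambda_i\varepsilon(s)$. Their joint law converges as $s\to\infty$.

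### 2.3 Two estimates in a near-critical window

In this subsection $G=\mathbb T$.

**Lemma 2.1.** *Fix $M$ and $\rho\in(0,1/4]$. Consider the event that, for some boundary point $z$ of $B_S$, three disjoint $W_M(S)$-arms, not all of one color, cross $A_{\rho'S,\rho S}(z)$, all inside or all outside $B_S$. Its probability tends to $0$ as $S\to\infty$ and then $\rho'\to0$.*

*Proof.* Put $\rho''=(\rho')^{1/4}$. If $z$ is within $\rho''S$ of a corner, that corner has an arm from distance $2\rho''S$ to $\rho S/2$, which has vanishing probability. Otherwise there are three half-plane arms from distance $2\rho'S$ to $\rho''S/2$ around one of $C/\rho'$ fixed points. By (iii) and (iv), this has probability at most $C(\rho')^{-1}(\rho'/\rho'')^{1.9}\to0$. ∎

The *crossing level* of an annulus is the least $p$ for which it has a $p$-open crossing. It is the weight of one site, which we call the *bottleneck*.

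**Lemma 2.2.** *Let $S\ge8r$ and $u\le S$. Let $J\subset W_1(S)$ be an interval, and let $\mathcal F$ depend only on the weights in $B_{u/8}$. The bottleneck $y$ of $A_{r,S}$ satisfies*
$$\mathbb P\big(\mathcal F,\ U_y\in J,\ u/2<\|y\|\le u\big)\le C\,\frac{|J|}{\varepsilon(u)}\,\mathbb P(\mathcal F).$$

*Proof.* At level $U_y$, the site $y$ lies on an open crossing and on a circuit whose other sites are closed. Let $d$ be its distance to the boundary of the annulus, capped at $u/8$. Then $y$ has four alternating arms to distance $d$. It also has three arms, of both colors, from $2d$ to $u/8$. These arms do not use $y$ or $B_{u/8}$.

At each level in $J$, they have probability at most $C\pi_4(d)\pi_3(d,u)\le C\pi_4(u)(u/d)^{0.6}$. The sum of this bound over $y$ is at most $Cu^2\pi_4(u)$. It remains to integrate over $U_y\in J$. ∎

## 3 Traps

### 3.1 Shielding by two circuits

**Lemma 3.1.** *The set $\mathcal T$ consists of those sites of $\mathcal I$ that lie in the infinite component of the uninvaded set at the moment when the ordinary process invades them.*

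*Proof.* Suppose that the ordinary process has invaded $I$, the process with trapping has invaded $J\subset I$, and $I\setminus J$ lies in finite components of $J^c$. Then $I^c$ and $J^c$ have the same infinite component $O$. A site of $O$ is adjacent to $I$ if and only if it is adjacent to $J$.

If the ordinary process next picks a site of $O$, that site is also the next choice with trapping. Otherwise it picks a site in a finite component of $J^c$. In both cases the hypothesis is preserved, and the second case cannot repeat forever. ∎

From now on we run only the ordinary process. Its definition gives the following rule.

**(G)** Just before a site of weight $p$ is invaded, every path with weights $<p$ that meets or neighbors the invaded set is already entirely invaded.

**Definition 3.2.** A *trap* at level $p$ in an annulus is a $p$-closed circuit together with a $p$-open circuit surrounding it. Let $\mathcal V_p(r,R)$ be the event that $A_{r,R}$ has a $p$-open crossing and contains no trap at any level.

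**Lemma 3.3.** *Fix $\kappa\in(0,1)$. Let $n=\|v\|$ be large and $p=p_c+\varepsilon(n^{1-\kappa})$. Then*
$$\mathbb P(v\in\mathcal T)\le\mathbb P\big(\mathcal V_p(1,n/4)\big)+Ce^{-cn^\kappa}.$$

*Proof.* Suppose that $A_{1,n/4}(v)$ contains a trap. The invader must touch the open circuit before the closed one. By (G), it completes the open circuit before invading any site of the closed one, and hence before invading $v$. So $v\notin\mathcal T$.

By (i) and (ii), except with probability $Ce^{-cn^\kappa}$, some $p$-open circuit of $A_{n/4,n/2}$ belongs to an infinite $p$-open cluster. After touching it, the process invades only $p$-open sites. In that case, $v\in\mathcal I$ implies that $A_{1,n/4}(v)$ has a $p$-open crossing. ∎

**Lemma 3.4.** *There are $c,C>0$ such that, for all $p\ge p_c$ and $R\ge2$,*
$$\mathbb P\big(\mathcal V_p(1,R)\big)\le CR^{-c}\,\mathbb P(X),$$
*where $X$ is the event that $A_{1,R}$ has a $p$-open crossing.*

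*Proof.* Consider a block $A_{s,16s}\subset A_{1,R}$ with $s$ larger than a suitable constant. Split it into four dyadic annuli $A^1,\dots,A^4$, numbered outward. The block has a $p$-open crossing with probability at least some $c_0>0$.

Choose $q\le p$ such that $A^2$ has a $q$-open crossing with probability exactly $c_0/2$. By (i), either $q\ge p_c$ or $s\le CL(q)$. So $A^3$ has a $q$-open circuit with probability $\varrho\ge c$. By the Harris inequality and independence, with probability at least $c_0\varrho-c_0\varrho/2$ this circuit exists, the block has a $p$-open crossing, and $A^2$ has no $q$-open crossing. Therefore
$$\mathbb P(\text{the block has a $p$-open crossing, and } A^2\cup A^3\text{ contains a trap})\ge c.\tag{3.1}$$

Now condition on the weights outside the block. Given $X$, the Harris inequality shows that $A^1$ and $A^4$ both contain $p$-open circuits with probability at least $c$. Reveal the innermost one in $A^1$, the outermost one in $A^4$, and all weights not strictly between them. The only part of $X$ left undecided is that the two circuits are connected. The weights between them are still independent and uniform. By (3.1), with probability at least $c$ the circuits are connected and there is a trap between them.

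Thus, given $X$ and the weights outside the block, the block contains a trap with probability at least $c$. Apply this successively to the disjoint blocks, whose number is of order $\log R$. ∎

### 3.2 Proofs of Theorem 1.1 and Proposition 1.3

*Proof of Theorem 1.1.* In the setting of Lemma 3.3, property (ii) gives $\mathbb P(X)\le C\pi_1(n^{1-\kappa})\le Cn^\kappa\pi_1(n)$. Take $\kappa$ smaller than the exponent in Lemma 3.4. Then $\mathbb P(v\in\mathcal T)\le Cn^{-c}\pi_1(n)$ for $\|v\|=n$. Summing over $v$, with $\pi_1(k)\le C(n/k)\pi_1(n)$, gives the first claim. Markov's inequality and Borel–Cantelli along powers of $2$ give the same bound almost surely, with a smaller $c$.

It remains to recall why $|\mathcal I\cap B_n|\ge n^{2-o(1)}\pi_1(n)$ almost surely. By the usual second-moment estimate, with probability at least $c$ the annulus $A_{m,10m}$ contains a $p_c$-open circuit connected, within the annulus, to at least $cm^2\pi_1(m)$ sites. The invader touches this circuit. Since critical clusters are finite, it eventually invades all these sites.

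These events are independent for $m=10^j$. By Borel–Cantelli, for all large $k$ one of them occurs with $k-\sqrt k\le j\le k$. This gives the required bound. ∎

*Proof of Proposition 1.3.* The critical level of this lattice is $1-p_c(\mathbb Z^2)$, and $p_c(\mathbb Z^2)>1/2$ [Hi82]. The invader therefore reaches an infinite $\frac12$-open cluster, and all but finitely many invaded sites are $\frac12$-open.

Nearest-neighbor $\frac12$-open clusters have exponential tails. So almost surely, for all large $n$, every nearest-neighbor connected subset of $\mathcal I$ meeting $B_n$ has diameter at most $C\log n$. A site of $\mathcal I\setminus\mathcal T$ is surrounded by a nearest-neighbor circuit in $\mathcal T$, since only such circuits block paths that may use diagonals. Hence every site of $\mathcal I\cap B_n$ is within distance $C\log n$ of $\mathcal T\cap B_{2n}$. ∎

## 4 Passages

From here on, $G=\mathbb T$.

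### 4.1 Setting and notations

**Definition 4.1.** A *$p$-passage* is a path whose initial part has weights $<p$ and whose remaining, final part has weights $>p$. Either part may be empty. Unless other endpoints are specified, it crosses the annulus under consideration from inside to outside.

Let $\mathcal E_{r,R}$ be the event that $A_{r,R}$ has a $p_c$-open crossing and a $p$-passage for every $p\in(0,1)$. Put $g(r,R)=\mathbb P(\mathcal E_{r,R})$. When $R<2r$, we take $\mathcal E_{r,R}$ to be the sure event.

Passages restrict to sub-annuli, so $g$ decreases as the annulus grows. Also, an open and a closed crossing at $p_c$ together provide passages at all levels. Hence, for $r\le S\le R$,
$$\pi_2(r,R)\le g(r,R)\le g(r,S)\,g(S,R).\tag{4.1}$$
A $p$-passage clearly rules out a trap at level $p$. The converse is almost true.

**Lemma 4.2.** *Suppose that an annulus has no $p$-passage. Then the innermost circuit $\Gamma^*$ with weights $\ge p$ and the outermost circuit $\Gamma$ with weights $\le p$ exist, and no site of $\Gamma$ is strictly inside $\Gamma^*$. If $p$ is not a weight, they form a trap.*

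*Proof.* No crossing has all weights $<p$ or all weights $>p$, so both circuits exist. A path with weights $>p$ from the outer boundary cannot reach $\Gamma^*$, since it would extend inward to a passage. Every site of $\Gamma$ neighbors such a path or lies on the outer boundary. ∎

### 4.2 Explorations

We isolate the configurations in which all passages can be prolonged at once. Fix parameters $M\ge1$ and $\delta,\eta,\eta'\in(0,1/10)$, with $\eta'<\eta/10$.

Let $S\ge8r$. Given a site $y\in A_{r,S}$, put $a=U_y$. Reveal the innermost circuit $\Gamma^*$ with weights $\ge a$, and all weights inside it. If $y\in\Gamma^*$, start an interface walk on the dual lattice between $y$ and its counterclockwise neighbor on $\Gamma^*$, heading outward. The walk keeps $a$-open sites on its right and $a$-closed sites on its left, revealing them as it goes. These sites form its *open side* and *closed side*.

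Stop the walk if it returns inside $\Gamma^*$, or when the next site to be revealed lies outside $B_S$. In the latter case we call that site the *tip* $z$. Say that $y$ is *good* if:

- **(a)** $y\in\Gamma^*$, the walk reaches a tip, and for each $p<a$ there is a $p$-passage from the inner boundary to $\Gamma^*$;
- **(b)** $p_c-M\varepsilon(S)\le a\le p_c-\delta\varepsilon(S)$;
- **(c)** $\Gamma^*\subset B_{(1-\eta)S}$, and the walk stays in $B_{\eta S/2}(z)$ after first entering $B_{\eta'S}(z)$.

These conditions depend only on revealed weights. Condition (a) forces $y$ to be the bottleneck, so at most one site is good. Let $\mathcal E^+_{r,S}$ be the event that there is a good site. On this event:

- **(In1)** every site of the open side is joined to the inner boundary by an $a$-open path;
- **(In2)** for each $p\le a$, every site of the closed side is reached from the inner boundary by a $p$-passage.

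For (In2) with $p<a$, prolong the passage in (a) along $\Gamma^*$ and the closed side. For $p=a$, use the path with weights $<a$ that leads to the starting neighbor of $y$. In particular $\mathcal E^+_{r,S}\subset\mathcal E_{r,S}$.

For $R\ge8S$, define $\mathcal E^-_{S,R}$ by the mirror construction, exchanging inside with outside and reversing the order of the weights. Thus $b=U_y$, and we reveal the outermost circuit $\Gamma$ with weights $\le b$, together with its exterior. The walk runs inward to a tip in $B_S$, with $y$ counted as closed. We start it so that, facing outward, its open side is again on the right. Conditions (a) and (c) are mirrored, and (b) is replaced by:

- **(b′)** $p_c-M\varepsilon(S)\le b\le p_c$, and $\Gamma$ is joined to the outer boundary by a $p_c$-open path.

On $\mathcal E^-_{S,R}$:

- **(Out1)** every site of the closed side is joined to the outer boundary by a path with weights $\ge b$;
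- **(Out2)** every site of the open side is joined to the outer boundary by a $p_c$-open path, and by a $p$-passage for each $p\ge b$.

**Lemma 4.3.** *For each $\theta>0$, the parameters and $S_0$ can be chosen so that, for $S\ge\max(S_0,8r)$ and $R\ge8S$,*
$$g(r,S)\le\mathbb P(\mathcal E^+_{r,S})+\theta\sum_{j\ge0}2^{-0.7j}g(r,2^{-j}S),\tag{4.2}$$
$$g(S,R)\le\mathbb P(\mathcal E^-_{S,R})+\pi_2(S,R)+\theta\sum_{j\ge0}2^{-0.7j}g(2^jS,R).\tag{4.3}$$

*Proof.* Suppose that $\mathcal E_{r,S}$ occurs, and let $y$ be the bottleneck, so that $a\le p_c$. We first check (a). No crossing has all weights $<a$, so $\Gamma^*$ exists, and an $a$-open crossing meets it at $y$. An $a$-passage meets $\Gamma^*$ in its final part, which gives an $a$-closed path from $\Gamma^*\setminus\{y\}$ to the outer boundary.

If the walk returned inside $\Gamma^*$, it would close up around $y$ into a loop enclosing either this closed path or the outer part of the open crossing. This is impossible, because both reach the outer boundary. The passages required in (a) are initial segments of those given by $\mathcal E_{r,S}$.

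So (b) or (c) fails on $\mathcal E_{r,S}\setminus\mathcal E^+_{r,S}$. There are four cases, and we choose $M,\eta,\eta',\delta$ in that order.

1. If $a<p_c-M\varepsilon(S)$, then $A_{S/2,S}$ is crossed at that level. This is unlikely for large $M$.
2. Suppose that $a\in W_M(S)$ and $\Gamma^*$ comes within $\eta S$ of the outer boundary. From there, two closed arms follow $\Gamma^*$ and an open arm leads inward, all to distance $S/4$. This is unlikely for small $\eta$, by Lemma 2.1.
3. If $a\in W_M(S)$ and only the second half of (c) fails, the walk crosses $A_{\eta'S,\eta S/2}(z)$ three times. Its sides give three disjoint arms of both colors inside $B_S$. This is unlikely for small $\eta'$, again by Lemma 2.1.
4. Suppose that $a>p_c-\delta\varepsilon(S)$ and $u/2<\|y\|\le u$, where $u=2^{-j}S$. By Lemma 2.2 and (2.1), this occurs together with $\mathcal E_{r,u/8}$ with probability at most $C\delta2^{-0.7j}g(r,u/8)$.

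The unlikely events in the first three cases depend only on $A_{S/2,S}$, so they are independent of $\mathcal E_{r,S/2}$. Summing gives (4.2).

For (4.3), suppose that $\mathcal E_{S,R}$ occurs. Let $b$ be the largest level for which some crossing has weights $\ge b$. If $b>p_c$, there are two arms at $p_c$, which accounts for $\pi_2(S,R)$. Otherwise the mirror argument gives (a), and the $p_c$-open crossing joins $\Gamma$ to the outer boundary. Failure of (c) is handled as above, within $A_{S,2S}$.

Finally, suppose that $b<q:=p_c-M\varepsilon(S)$, and let $j$ be minimal with $\Gamma\subset B_{2^jS}$. That box contains a $q$-open path of diameter at least $2^{j-1}S$. This event is independent of $\mathcal E_{2^jS,R}$. Its probability is at most $Ce^{-c2^jS/L(q)}$, which is below $\theta2^{-j-1}$ for large $M$. ∎

### 4.3 Gluing

**Lemma 4.4.** *Fix parameters for $\mathcal E^+$ and, separately, for $\mathcal E^-$. There are $K,S_0,c$ such that, for $S\ge\max(S_0,8r)$ and $R\ge8KS$,*
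$$g(r,R)\ge c\,\mathbb P(\mathcal E^+_{r,S})\,\mathbb P(\mathcal E^-_{KS,R}),\qquad \mathbb P(\mathcal F_S)\ge c\,\mathbb P(\mathcal E^+_{r,S})\,\pi_2(KS,R).$$
*Here $\mathcal F_S$ is the event that $\mathcal E_{r,R}$ occurs, $A_{S,KS}$ has a $p_c$-open circuit, and $A_{2KS,R}$ has a $p_c$-closed crossing.*

*Proof.* Condition on the two independent explorations, both successful. The unrevealed weights are independent and uniform. By (b), (b′) and (2.1), we have $a<b$ if $K$ is large. We will construct, with conditional probability at least $c$:

1. an $a$-open path between the two open sides;
2. an $a$-closed path between the two closed sides;
3. a path from the inner open side to the outer closed side that is first $a$-open and then $p_c$-closed;
4. a $p_c$-open circuit in $A_{S,KS}$.

These imply $\mathcal E_{r,R}$. For $p\le a$, concatenate (In2), path 2 and (Out1). For $a<p<b$, concatenate (In1), path 3 and (Out1). For $p\ge b$, and for the $p_c$-open crossing, concatenate (In1), path 1 and (Out2).

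*Reaching the sides.* By (c), the last piece of the inner walk cuts $B_S\cap B_{\eta S/2}(z)$ in two. Every revealed site of $B_{\eta'S/2}(z)$ borders this piece. Take two disjoint half-annuli around $z$, of size comparable to $\eta'S$, in $B_S\cap B_{\eta'S/2}(z)$. A path that enters the first from the right of $z$ and goes around $z$ must meet a revealed site, and the first such site is on the open side. Entering the second from the left leads to the closed side. The same holds at the outer tip.

We may therefore give the revealed sites fresh weights, apply RSW in these half-annuli, and stop each path just before its first revealed site.

*Corridors.* Join the corresponding half-annuli by two disjoint corridors through $A_{S,KS}$, one for open paths and one for closed paths. Add a ring around the origin for circuit 4. Outside the ring, add a branch from the closed corridor to the open corridor.

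All these can be made of a bounded number of rectangles with sides comparable to $S$, where the constants depend on the parameters and $K$. In the open corridor we require $a$-open crossings, and in the ring $p_c$-open crossings. In the closed corridor and the branch we require $p_c$-closed crossings. Each has probability at least $c$, since $L(a)\ge cS$.

*Junctions.* The two colors meet in two places, and there we modify these requirements.

The ring crosses the closed corridor in a cross formed by two rectangles, whose sides are fixed multiples of $KS$. We require a $p_c$-open lengthwise crossing of the rectangle in the ring, and an $a$-closed lengthwise crossing of the other. Since $L(a)\le C(\delta)S$, this has probability at least $c_1-Ce^{-cK}$, where $c_1>0$ is universal. We fix $K$ so that this is at least $c_1/2$.

The branch meets the open corridor in a T shape. We require an $a$-open crossing of the bar, adjacent to a $p_c$-closed path running along the stem. Explore the $a$-open crossing of the bar farthest from the stem. The weights on the stem's side of it are unrevealed, so RSW gives the closed path. This event also has probability at least $c$.

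Condition on the weights in the central squares of the two junctions. All remaining requirements are then favored by low weights in the open corridor and the ring, and by high weights in the closed corridor and the branch. Outside the central squares these regions are disjoint. The Harris inequality, with the order reversed on the second region, bounds the probability of the intersection from below. With the usual widthwise crossings in the overlaps, the pieces join into 1–4. This proves the first inequality.

For the second, replace the outer exploration by an open and a closed arm of $A_{KS,R}$ at $p_c$. By the separation theorem ([Ke87]; [No08, Theorem 11, Proposition 12 and Lemma 13]), with probability at least $c\pi_2(KS,R)$ these arms end in prescribed zones, where they can be attached to RSW crossings of their own color by the same form of the Harris inequality. They satisfy (Out1) and (Out2) with $b=p_c$, so the construction applies and yields $\mathcal F_S$. ∎

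**Proposition 4.5.** *There is $c>0$ such that, for all $1\le r\le S\le R$,*
$$g(r,R)\ge c\,(S/R)^{1/2}g(r,S),\tag{4.4}$$
$$g(r,R)\ge c\,g(r,S)\,g(S,R),\tag{4.5}$$
$$g(r,R)\ge c\log(R/r)\,\pi_2(r,R).\tag{4.6}$$
*Moreover, for a suitable choice of parameters and $S_0$,*
$$\mathbb P(\mathcal E^+_{r,S})\ge\tfrac12\,g(r,S)\quad\text{whenever }S\ge\max(S_0,8r).\tag{4.7}$$

*Proof.* Take the parameters of Lemma 4.3 for $\theta=1/16$, so that $\theta\sum_j2^{-0.2j}<1/2$. Let $u$ maximize $u^{1/2}g(r,u)$ over the scales $u=2^{-j}S$, $j\ge0$.

If $u\ge\max(S_0,8r)$, maximality and (4.2) give $\mathbb P(\mathcal E^+_{r,u})\ge g(r,u)/2$. By the second inequality of Lemma 4.4 and (2.1),
$$g(r,R)\ge g(r,8KR)\ge c\,(u/R)^{1/2}g(r,u)\ge c\,(S/R)^{1/2}g(r,S).$$
Otherwise $u\le Cr$, and $(S/R)^{1/2}g(r,S)\le C(r/R)^{1/2}\le Cg(r,R)$ by (4.1). This proves (4.4).

It follows that $g(r,2^{-j}S)\le C2^{j/2}g(r,S)$ at every scale. Applying (4.2) with a smaller $\theta$ gives (4.7). We use these new parameters for $\mathcal E^+$ from now on, and keep the old ones for $\mathcal E^-$.

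For (4.5), put $S'=8KS_0S$, and let $u$ maximize $u^{-1/2}g(u,R)$ over $u=2^jS'$, $j\ge0$. Then
$$g(S,R)\le g(S',R)\le C(S/u)^{1/2}g(u,R).$$
If $u>R/8$, this and (4.4) give (4.5). Otherwise, maximality and (4.3) give $g(u,R)\le2\mathbb P(\mathcal E^-_{u,R})+2\pi_2(u,R)$. By Lemma 4.4, (4.7) and (4.4),
$$g(r,R)\ge c\,g(r,u/K)\,g(u,R)\ge c\,(S/u)^{1/2}g(r,S)\,g(u,R)\ge c\,g(r,S)\,g(S,R).$$

Finally, put $S_j=8S_0r(2K)^j$, for those $j\ge0$ with $8KS_j\le R$. The events $\mathcal F_{S_j}$ are disjoint, because the closed crossing in one excludes the open circuit in every later one. Each has probability at least $c\,\pi_2(r,S_j)\pi_2(KS_j,R)\ge c\,\pi_2(r,R)$. Summing, and using (4.1) when $R/r$ is bounded, gives (4.6). ∎

## 5 The dimension of the invaded cluster

### 5.1 Existence of the exponent

**Lemma 5.1.** *For each integer $K\ge8$, the limit $\varphi(K)=\lim_{s\to\infty}g(s,Ks)$ exists. If $0\le p(s)-p_c=o(\varepsilon(s))$, then $\mathbb P(\mathcal V_{p(s)}(s,Ks))\to\varphi(K)$ as well.*

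*Proof.* We work in $A_{s,Ks}$ and omit the radii. Take a grid of levels of mesh $h\varepsilon(s)$, running from $p_c-M\varepsilon(s)$ to $p_c$. Let $\mathcal E'$ be the event that there is a $p_c$-open crossing and no trap at any grid level. Then $\mathcal E\subset\mathcal V_{p_c}\subset\mathcal E'$, and $\mathbb P(\mathcal V_{p(s)}\setminus\mathcal V_{p_c})\to0$ by Lemma 2.2. It suffices to show that $\mathbb P(\mathcal E')$ converges, and that $\mathbb P(\mathcal E'\setminus\mathcal E)$ can be made small.

*Convergence.* If a trap exists at a given level, the innermost closed circuit and the outermost open circuit form one. Suppose that they come within $\eta's$ of each other, where $\eta'\ll\eta$. If this happens within $\eta s$ of the boundary, the event of Lemma 2.1 occurs. Otherwise there are six arms from distance $2\eta's$ to $\eta s/2$: two along each circuit, an open one leading inward and a closed one leading outward. Since $\alpha_6>2$, both possibilities are unlikely if $\eta$ and then $\eta'$ are small.

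In all other cases, the circuits are separated by a polygon drawn on a grid of mesh $\eta's/10$. So, up to an arbitrarily small probability, $\mathcal E'$ is a fixed Boolean combination of finitely many events from (v). Hence $\mathbb P(\mathcal E')$ converges.

*Approximation.* For large $M$, there is a closed crossing at the lowest grid level with probability close to $1$. Assume this, and suppose that $\mathcal E'\setminus\mathcal E$ occurs. By Lemma 4.2, passages exist almost surely at all grid levels. So some level $p$ without a passage lies between consecutive grid levels $p^-$ and $p^+$. Let $\Gamma^*$ and $\Gamma$ be as in that lemma.

If the circuits share a site, that site has six arms, or is within $\eta s$ of the boundary. The first possibility has probability at most $Cs^2\pi_6(\eta s)\to0$ by (iv), and the second is covered by Lemma 2.1.

If they are disjoint, move $p$ slightly so that it is not a weight and they form a trap. The $p^-$-passage contains a $p^-$-closed path from $\Gamma^*$ to the outer boundary. Let $x$ be the site whose opening destroys the last such connection as the level increases. Then $p^-<U_x<p$. At level $U_x$, the site $x$ has four alternating arms: two along an open circuit, one to the outer boundary, and one to $\Gamma^*$ and along it. Symmetrically, the site $y$ that first connects the inner boundary to $\Gamma$ has four alternating arms, and $p<U_y<p^+$.

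By Lemma 2.1, we may assume that $x$ and $y$ are at distance at least $\eta s$ from the boundary. For a given pair at distance $d$, (iv) and quasi-multiplicativity bound the probability of the arms by $C\pi_4(d)\pi_4(s)$. The sum over pairs is at most $C\varepsilon(s)^{-2}$. Independently of the arms, both weights fall in one grid interval with probability at most $Mh\varepsilon(s)^2$. The total is at most $C(M,K,\eta)\,h$.

Let $s\to\infty$, $h\to0$, $\eta\to0$ and $M\to\infty$, in that order. ∎

**Proposition 5.2.** *There is $\beta\in(5/48,1/4)$ such that $\varphi(K)=K^{-\beta+o(1)}$ along powers of $8$, and $g(r,n)=n^{-\beta+o(1)}$ for each fixed $r$.*

*Proof.* By (4.1), $\varphi$ is positive and submultiplicative, which defines $\beta$. Cut $A_{r,n}$ into annuli of ratio $K$. By (4.1) and (4.5), each cut changes the probability by at most a constant factor independent of $K$. Letting $n\to\infty$ and then $K\to\infty$ gives the asymptotics of $g$.

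Lemma 3.4 gives $g(1,n)\le Cn^{-c}\pi_1(n)$, so $\beta>5/48$. By (4.5) and (4.6), $g(1,K^j)\ge(c\log K)^j\pi_2(K^j)$. Choosing $K$ with $c\log K>1$ gives $\beta<1/4$. ∎

### 5.2 Protected sites

Use the parameters of (4.7), and let $r$ be a large constant, fixed below. For $m=10^k$ large, put $S=m/8$ and consider sites $v\in B_S((5m,0))$.

Call $x\in A_{r,S}(v)$ *exceptional* if $U_x\le p_c$ and five disjoint arms join neighbors of $x$ to distance $\|x-v\|/2$ from $x$, with two having weights $>U_x$, two having weights $<U_x$, and the fifth being $p_c$-open.

**Definition 5.3.** The site $v$ is *protected* if the following hold.

1. The event $\mathcal E^+_{r,S}$, centered at $v$, occurs. Let $y$, $a$ and $\Gamma^*$ be as in its definition.
2. An $a$-open path in $A_{m,10m}$ joins the open side to an $a$-open circuit $\Gamma_0$ of $A_{m,2m}$.
3. An $a$-closed path in $A_{2m,10m}$ joins the closed side to an $a$-closed circuit of $A_{9m,10m}$.
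4. No site of $A_{r,S}(v)$ is exceptional.

This event depends only on the weights in $A_{m,10m}$.

**Lemma 5.4.** *If $v$ is protected, then $\mathcal T$ meets $B_{r+1}(v)$.*

*Proof.* Let $t$ be the first time at which a neighbor of $B_r(v)$ is invaded. The invader first touches $\Gamma_0$, which is joined to such a neighbor by an $a$-open path. From then until time $t$, it invades only $a$-open sites. These are confined by the circuit in condition 3, so $t$ is finite. All sites outside $B_{2m}$ invaded by time $t$ are thus $a$-open.

By Lemma 3.1, it suffices to show that no circuit $\Gamma$ around $B_r(v)$ is completely invaded before time $t$. Suppose that one is. It avoids $\Gamma^*\setminus\{y\}$, the closed side, the closed path and circuit in condition 3, and the exterior of that circuit. So $\Gamma\setminus\{y\}$ cannot lie outside $\Gamma^*$, as it would not separate $B_r(v)$ from infinity. It therefore lies inside $\Gamma^*$, and $\Gamma\subset A_{r,S}(v)$.

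Let $x$ be the first invaded site of $\Gamma$. Among the sites invaded after $x$, up to and including time $t$, let $w$ have the largest weight, and put $p=U_w$. By (G), all of $\Gamma\setminus\{w\}$ is invaded before $w$.

Consider a $p$-passage of $A_{r,S}(v)$. Its initial part cannot meet $\Gamma$, since otherwise (G) would show that a neighbor of $B_r(v)$ is invaded before $w$. So its final part meets $\Gamma$. This is possible only at $x$, and only if $U_x>p$.

We show that $x$ is then exceptional. Let $I$ be the set invaded before $x$. Let $H$ be the union of $B_r(v)$ and all paths with weights $<U_x$ starting at its neighbors. Since $U_x\le a$, the set $H$ lies inside $\Gamma^*$. By (G) and the definition of $t$, it neither meets nor neighbors $I$. Hence the innermost circuit $\Gamma'$ around $B_r(v)$ with weights $\ge U_x$ separates $H$ from $I$.

The sites invaded after $x$ and up to time $t$ have weights below $U_x$, so none of them neighbors $I$. They therefore contain a path from a neighbor of $x$ to a neighbor of $B_r(v)$. Thus $x$ is adjacent to both $H$ and $I$, which forces $x\in\Gamma'$.

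Now $\Gamma'$ gives two arms with weights $>U_x$, and $\Gamma$ gives two arms with weights $<U_x$. A path in $I$ leading toward the origin gives a fifth arm, disjoint from these and $a$-open. This contradicts condition 4. ∎

**Lemma 5.5.** *If $r$ is large enough, there is $c>0$ such that, for all large $m$, there are at least $cm^2g(r,m)$ protected sites with probability at least $c$.*

*Proof.* Given a successful exploration around $v$, conditions 2 and 3 can be met using two disjoint corridors, as in Lemma 4.4. No junction is needed. By (4.7), conditions 1–3 hold with probability at least $c_1g(r,S)$, where $c_1$ does not depend on $r$.

Let $u=\|x-v\|$ and $\ell=u^{0.99}$. If $x$ is exceptional and $U_x\le p_c-\varepsilon(\ell)$, there is a long open arm at that level, which has probability at most $Ce^{-cu^{0.01}}$. If instead $U_x>p_c-\varepsilon(\ell)$, the five arms are $W_1(\ell)$-arms, and the probability is at most $C\varepsilon(\ell)\pi_5(\ell)$. So $x$ is exceptional with probability at most $Cu^{-5/2}$.

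The existence of an exceptional site in $A_{u,2u}(v)$ thus has probability at most $Cu^{-1/2}$, and it depends only on $A_{u/2,3u}(v)$. By (4.5), it occurs together with condition 1 with probability at most
$$Cu^{-1/2}g(r,u/2)\,g(3u,S)\le Cu^{-1/2}g(r,S).$$
The sum over $u=2^jr$ is at most $Cr^{-1/2}g(r,S)$. Fix $r$ so that this is at most $c_1g(r,S)/2$. Each $v$ is then protected with probability at least $c_1g(r,S)/2$.

If two sites at distance $d\ge1$ are protected, the event $\mathcal E$ occurs in three disjoint annuli. By (4.4) and (4.5), this has probability at most
$$g(r,d/3)^2\,g(2d,S)\le C(S/d)^{1/2}g(r,S)^2.$$
The number of protected sites therefore has mean at least $cS^2g(r,S)$ and second moment at most $CS^4g(r,S)^2$. The Paley–Zygmund inequality concludes the proof. ∎

### 5.3 Proof of Theorem 1.2

Put $D=2-\beta$, which lies in $(7/4,91/48)$ by Proposition 5.2.

For the upper bound, fix a small $\kappa>0$ and a power $K$ of $8$. Let $v$, $n$ and $p$ be as in Lemma 3.3. The event $\mathcal V_p(1,n/4)$ implies the independent events $\mathcal V_p(s,Ks)$, for $s=K^j$ with $Ks\le n^{1-2\kappa}$. At these scales, (2.1) gives $p-p_c\le Cs^{-0.7\kappa}\varepsilon(s)$. By Lemma 5.1, all but a bounded number of these events have probability at most $2\varphi(K)$. Hence
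$$\mathbb P(v\in\mathcal T)\le C\,n^{(1-2\kappa)\log(2\varphi(K))/\log K}.$$
Letting $K\to\infty$ and $\kappa\to0$, and summing over $v$, gives $\mathbb E|\mathcal T\cap B_n|\le n^{D+o(1)}$. Markov's inequality and Borel–Cantelli along powers of $2$ give the same bound almost surely.

For the lower bound, the events of Lemma 5.5 for $m=10^j$ are independent. Almost surely, for all large $k$, one of them occurs with $k-\sqrt k\le j\le k$. By Lemma 5.4, every protected site is within distance $r+1$ of a site of $\mathcal T$, and each site of $\mathcal T$ serves at most $(2r+3)^2$ of them. With Proposition 5.2, this gives $|\mathcal T\cap B_n|\ge n^{D-o(1)}$ almost surely. The lower bound on the expectation follows. ∎
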